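# The Minimal Volume of Simply Connected Six-Manifolds

Claude

*Autonomous unpublished manuscript*

For a closed smooth manifold $M$, let $\operatorname{MinVol}(M)$ denote the infimum of $\operatorname{Vol}(M,g)$ over all Riemannian metrics $g$ with sectional curvature $|K_g|\le 1$, and let $\chi(M)$ be the Euler characteristic. We refer to [Gr] and [CG] for background. All manifolds are smooth, and homology has integer coefficients.

In this paper we determine the minimal volume of every closed simply connected $6$-manifold, up to a universal factor.

Gromov [Gr] bounded the minimal volume from below by the simplicial volume, the Euler characteristic and the Pontryagin numbers. The first of these vanishes for simply connected manifolds, so one may ask whether, in dimension at least five, their characteristic numbers also bound the minimal volume from above. In odd dimensions, Paternain and Petean [PP1] raised the possibility that all such manifolds carry polarized $\mathcal F$-structures, which would give a positive answer.

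The closest earlier results concern vanishing:

- A manifold with a locally free circle action, or more generally with a polarized $\mathcal F$-structure, has zero minimal volume [Gr], [CG].
- Simply connected spin $5$-manifolds, and some non-spin ones, have such structures [PP1].
- In dimension six, examples come from free circle actions [GoL]. A simply connected Calabi–Yau threefold with a polarized $\mathcal F$-structure is given in [PP2]. See [To] for constructions by surgery along loops and tori.

When $\chi\ne0$ the manifold cannot collapse, and one needs an estimate which is uniform over the infinitely many manifolds with a given Euler characteristic. We prove the following:

**Theorem 0.1** *There are constants $c,C>0$ such that every closed simply connected $6$-manifold $M$ satisfies*
$$c\,|\chi(M)|\ \le\ \operatorname{MinVol}(M)\ \le\ C\,|\chi(M)|.$$

The left inequality is a classical consequence of the Chern–Gauss–Bonnet formula. In the right inequality, $C$ is independent of the Betti numbers, the torsion, the cup product and the characteristic classes of $M$. We do not find the best constants, and we do not answer the question in higher dimensions.

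The proof cuts $M$ into pieces with locally free circle actions and at most $|\chi(M)|$ further pieces, taken from a fixed list of four. As in the work of Gromov and Lawson on scalar curvature [GrL], we start from explicit bordism generators. Section 2 shows that $\mathbf{CP}^3$ and $\mathbf{CP}^2\times\mathbf{CP}^1$ suffice. These carry circle actions whose fixed points occur in opposite pairs. In Section 3 we join pairs by tubes until the Euler characteristic is correct. Cancellation of fixed points by equivariant sums is a standard device, used in dimension six by Jang [Ja].

Each tube creates a loop, and the manifold obtained also has too much second homology. The key count is that there are at least as many loops as unwanted homology generators. In Section 4 we remove one of each by a single surgery along a torus transverse to the orbits. A theorem of Kreck identifies the result with $M$. Section 5 constructs the metrics, by the method of Gromov and Cheeger–Gromov.

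## 1 Preliminaries.

Let $H$ be a finitely generated abelian group and $w:H\to\mathbf Z/2$ a homomorphism. Let $B$ be the homotopy pullback of
$$K(H,2)\xrightarrow{\ w\ }K(\mathbf Z/2,2)\xleftarrow{\ w_2\ }BSO,$$
and let $\Omega_6(H,w)$ be the bordism group of $6$-manifolds with a normal $B$-structure. We have $\pi_1(B)=0$, $\pi_2(B)=H$ and $\pi_3(B)=0$.

**Definition 1.1** *A marking of a compact, oriented, simply connected manifold $N$ is a homomorphism $\varphi:H_2(N)\to H$ with $w\circ\varphi=w_2(N)$.*

Since $H^2(N;H)=\operatorname{Hom}(H_2(N),H)$ and $H^1(N;\mathbf Z/2)=0$, a marking is the same thing as a normal $B$-structure inducing the orientation. If $\varphi$ is an isomorphism, then $N\to B$ is $3$-connected and $B$ is the normal $2$-type of $N$. We use two classification results.

**Theorem 1.2** (Kreck [Kr], Corollary 1 and Theorem D) *Every class in $\Omega_6(H,w)$ is represented by a closed simply connected manifold whose marking is an isomorphism. Two such representatives of the same class are diffeomorphic if they have the same Euler characteristic.*

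Kreck attributes this case of Theorem D, in which the middle dimension is odd, to Freedman.

**Theorem 1.3** (Wall [Wa], Jupp [Ju]) *A closed, oriented, simply connected $6$-manifold with torsion-free homology is determined up to diffeomorphism by $b_3$ and the group $H^2$, together with $w_2$ and the forms*
$$\mu(x,y,z)=\int xyz,\qquad p(x)=\int p_1x .$$
*For every integral lift $\omega$ of $w_2$ one has*
$$\mu(\omega,\omega,\omega)\equiv p(\omega)\pmod{48}.\tag{1.1}$$

Taking the alternating sum of (1.1) for $\omega$, $\omega+2x$, $\omega+2y$ and $\omega+2x+2y$ gives
$$\mu(x,x,y)+\mu(x,y,y)\equiv\mu(\omega,x,y)\pmod 2.\tag{1.2}$$

We next describe the decompositions we are looking for.

**Definition 1.4** *A cap is one of the following four manifolds, with the given circle action on its boundary:*

(1) *the unit ball in $\mathbf C^3$, with the linear action of weights $(1,1,2)$, $(1,1,3)$ or $(1,2,3)$;*

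(2) *$(S^1\times D^5)\,\#\,(S^3\times S^3)$, with the action on the first factor of $S^1\times S^4$.*

**Definition 1.5** *An admissible decomposition of a closed $6$-manifold consists of compact pieces $P_0,P_1,\dots,P_m$ and a number of caps, such that:*

(1) *Each $P_i$ has a circle action without fixed points.*

(2) *Each piece other than $P_0$ has connected boundary and is glued to a component of $\partial P_0$.*

(3) *The caps are glued equivariantly.*

(4) *For $i\ge1$ we have $\partial P_i\cong S^1\times S^1\times S^1\times S^2$, where the action of $P_0$ rotates the first factor and that of $P_i$ rotates the second.*

## 2 Generators of the bordism group.

For $g,h\in H$ with $w(g)=1$ and $w(h)=0$, define two marked manifolds:

- $X(h)$ is $\mathbf{CP}^3$, with the class of a line sent to $h$.
- $Y(g,h)$ is $\mathbf{CP}^2\times\mathbf{CP}^1$, with a line in the first factor sent to $g$ and the second factor sent to $h$.

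Complex conjugation on $\mathbf{CP}^3$, respectively on $\mathbf{CP}^1$, shows that $X(-h)=-X(h)$ and $Y(g,-h)=-Y(g,h)$ in $\Omega_6(H,w)$. Also $Y(g,0)$ bounds $\mathbf{CP}^2\times D^3$.

**Lemma 2.1** *Every closed simply connected marked $6$-manifold $N$ is bordant to one with torsion-free homology.*

*Proof:* By duality the torsion subgroups of $H_2(N)$ and $H_3(N)$ are isomorphic, and the other homology groups are free. Let $z\ne0$ be a torsion class in $H_3(N)$. By the theorems of Hurewicz and Whitney it is represented by an embedded sphere. Its normal bundle is trivial, since $\pi_2(SO(3))=0$.

Let $N_0$ be the exterior of this sphere and $N'$ the result of surgery on it. As $z$ has intersection number zero with every class, $H_3(N_0)\cong H_3(N)$. Hence $H_3(N')\cong H_3(N)/\langle z\rangle$ has smaller torsion subgroup. The manifold $N'$ is simply connected. The trace is homotopy equivalent to $N$ with a $4$-cell attached, so the marking extends over it. We conclude by induction. ∎

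Now let $F$ be a free abelian group of finite rank and $v:F\to\mathbf Z/2$ a homomorphism. Pulling back cohomology classes from $K(F,2)$, we attach to a class in $\Omega_6(F,v)$ forms $\mu$ and $p$ on $F^*=\operatorname{Hom}(F,\mathbf Z)$. They are additive in the class. By Theorems 1.2 and 1.3 they satisfy (1.1) for all $\omega\in F^*$ reducing to $v$.

**Lemma 2.2** *A class in $\Omega_6(F,v)$ with $\mu=0$ and $p=0$ is zero.*

*Proof:* Choose a representative $N$ whose marking is an isomorphism. By Theorem 1.3, $N$ is a connected sum of copies of $S^3\times S^3$ and of linear $S^4$-bundles over $S^2$. It bounds the boundary connected sum $W$ of the corresponding copies of $S^3\times D^4$ and $D^5$-bundles. Since $W$ is simply connected and $H_2(N)\to H_2(W)$ is an isomorphism, the marking extends. ∎

**Proposition 2.3** *For any $(H,w)$, every class in $\Omega_6(H,w)$ is a sum of classes $X(h)$ and $Y(g,h)$.*

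*Proof:* By Theorem 1.2 and Lemma 2.1 the class is represented by some $(N,\varphi)$ with $F=H_2(N)$ free. It is the image of $[N,\mathrm{id}]\in\Omega_6(F,v)$, where $v=w_2(N)$. The map induced by $\varphi$ sends generators of the stated form to generators of the same form. So it suffices to treat $(F,v)$.

For $X(h)$ the invariants are
$$\mu(x,y,z)=x(h)y(h)z(h),\qquad p(x)=4x(h),$$
and for $Y(g,h)$ they are
$$\mu(x,y,z)=x(g)y(g)z(h)+x(g)y(h)z(g)+x(h)y(g)z(g),\qquad p(x)=3x(h).$$
We reduce the invariants of a given class to zero by adding integer multiples of these.

If $v=0$, choose a basis $e_1,\dots,e_r$ of $F$. If $v\ne0$, choose a basis $e_0,\dots,e_r$ with $v(e_0)=1$ and $v(e_i)=0$ for $i\geq 1$. Let $x_i$ be the dual basis and put $\mu_{ijk}=\mu(x_i,x_j,x_k)$.

Suppose first that $v\ne0$. Relation (1.2), with $\omega=x_0$ and $x=y=x_j$, shows that $\mu_{0jj}$ is even for all $j\ge0$. We clear the entries with an index $0$ in three steps.

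(a) The class $X(2e_0)-Y(e_0,2e_0)$ has $\mu_{000}=8-6=2$, so we can arrange $\mu_{000}=0$.

(b) For $i,j,k,l\ge1$, the class $Y(e_0+e_i,e_j)$ has $\mu_{000}=0$ and $\mu_{0kl}=\delta_{ki}\delta_{lj}+\delta_{kj}\delta_{li}$. So we can also arrange $\mu_{0kl}=0$ for all $k,l\geq 1$.

(c) For $j\ge1$, the only nonzero entry of $Y(e_0,e_j)$ is $\mu_{00j}=1$, up to the order of the indices. So we can also arrange $\mu_{00j}=0$.

In both cases, only entries with all indices positive now remain, and (1.2) gives $\mu_{iij}\equiv\mu_{ijj}\pmod 2$. We clear $\mu_{ijk}$ for distinct $i,j,k$ using $X(e_i+e_j+e_k)$. We then clear $(\mu_{iij},\mu_{ijj})$ for $i\ne j$ using $X(e_i\pm e_j)$, for which this pair is $(\pm1,1)$. Finally we clear $\mu_{iii}$ using $X(e_i)$.

Now $\mu=0$, so $p(\omega)\equiv0\pmod{48}$ for every lift $\omega$ of $v$. Comparing $\omega$ with $\omega+2x$ shows that $p(x)=24x(h)$ for some $h\in F$. Then $\omega(h)$ is even, so $v(h)=0$. These are the invariants of $8X(h)-X(2h)$, and Lemma 2.2 finishes the proof. ∎

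## 3 Circle actions on the generators.

At an isolated fixed point of a circle action on an oriented $6$-manifold, write the oriented tangent representation as $\mathbf C^3$ with weights $(a_1,a_2,a_3)$. The *type* of the point is the unordered triple $(|a_1|,|a_2|,|a_3|)$, and its *sign* is the sign of $a_1a_2a_3$. Call two fixed points *opposite* if they have the same type and different signs.

The tangent representations at opposite points are related by an orientation-reversing equivariant isometry. Hence we may delete invariant balls around the two points and insert an invariant tube $S^5\times[0,1]$, and the result is again oriented.

Let $t\in S^1$ act on $\mathbf{CP}^3$ and on $\mathbf{CP}^2\times\mathbf{CP}^1$ by
$$(z_0:tz_1:t^2z_2:t^3z_3)\qquad\text{and}\qquad\big((z_0:tz_1:t^2z_2),(u_0:t^3u_1)\big).$$
The weights at the fixed points are
$$(1,2,3),\quad(-3,-2,-1),\quad(-1,1,2),\quad(-2,-1,1)$$
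in the first case, and
$$(1,2,\pm3),\quad(-1,1,\pm3),\quad(-2,-1,\pm3)$$
in the second. Both actions have the following properties:

(I) The fixed points can be grouped in opposite pairs, and their types are among those in Definition 1.4 (1).

(II) The points with nontrivial stabilizer lie in a finite union of submanifolds of dimension at most $2$.

For (II), note that every component of the fixed locus of a finite subgroup is projective and invariant, so it contains a fixed point of the circle. The three weights there are pairwise coprime.

**Proposition 3.1** *Every class in $\Omega_6(H,w)$ is represented by a simply connected manifold $Z$ with a surjective marking $\varphi$, such that $H_2(Z)$ is free of some rank $b$, and $Z$ has a circle action satisfying* (I) *and* (II) *with $\chi(Z)=2b+2$ fixed points.*

*Proof:* Write the class as in Proposition 2.3. Add $X(h)+X(-h)$ for each $h$ in a nonempty finite generating set of $\ker w$. If $w\ne0$, add also $Y(g,0)$ for some $g$ with $w(g)=1$. The class is unchanged, and the images of the markings now generate $H$.

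Each summand has fixed points of type $(1,2,3)$ of both signs. Order the summands, and join a negative point of this type in each to a positive one in the next. The resulting equivariant connected sum has the required properties. ∎

## 4 Surgery along transverse tori.

**Theorem 4.1** *Every closed simply connected $6$-manifold $M$ has an admissible decomposition with at most $|\chi(M)|$ caps.*

*Proof:* Orient $M$, and put $H=H_2(M)$ and $w=w_2(M)$. Let $(Z,\varphi)$ be given by Proposition 3.1 for the class $[M,\mathrm{id}]$. Since $b_3(M)$ is even, so is $\chi(M)=2+2b_2(M)-b_3(M)$. Set
$$k=\max\{0,\chi(M)/2\},\qquad m=b+1-k .$$
As $0\le k\le b_2(M)+1$, we have
$$b+1\ \ge\ m\ \ge\ b-b_2(M)=\operatorname{rank}\ker\varphi.\tag{4.1}$$
The group $\ker\varphi$ is free, so it is generated by $m$ elements $h_1,\dots,h_m$, some of which may be zero.

Join $m$ opposite pairs of fixed points of $Z$ by invariant tubes. We obtain
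$$Q\cong Z\,\#\,m(S^1\times S^5),$$
with $\chi(Q)=2k$. It has a circle action with $2k$ fixed points which still satisfies (II). The group $\pi_1(Q)$ is free on generators $\lambda_1,\dots,\lambda_m$. Moreover $H_2(Q)=H_2(Z)$, and all its classes are spherical.

*The tori.* Write $T^2=S^1_u\times S^1_v$. Collapsing the $u$-circle gives a space homotopy equivalent to $S^1\vee S^2$. Hence there are maps $f_i:T^2\to Q$ which send the $v$-circle to $\lambda_i$ and the fundamental class to $h_i$. By (II) and general position, we may assume that their images lie in the open set $Q^\circ$ where the action is free.

The quotient $Q^\circ/S^1$ is an oriented $5$-manifold. The projections of the $f_i$ to it are therefore homotopic to disjoint embeddings. Lifting the homotopies, we may assume that the projections are themselves disjoint embeddings. Their normal bundles $\nu_i$ are oriented of rank $3$, and $f_i^*TQ\cong\nu_i\oplus\mathbf R^3$. Thus
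$$\langle w_2(\nu_i),[T^2]\rangle=w_2(Q)(h_i)=w(\varphi(h_i))=0,$$
so $\nu_i$ is trivial. The circle bundle $Q^\circ\to Q^\circ/S^1$ is trivial over the $i$-th torus, since $f_i$ is a section. We get disjoint invariant neighborhoods
$$U_i=S^1_t\times S^1_u\times S^1_v\times D^3\subset Q^\circ,$$
in which the action rotates the first factor and $f_i(u,v)=(1,u,v,0)$.

*The surgeries.* Choose a disc $D^4$ centered at $(1,0)$ in the interior of $S^1_t\times D^3$. Inside each $U_i$ replace
$$S^1_u\times S^1_v\times D^4\qquad\text{by}\qquad S^1_u\times D^2\times S^3,$$
where $\partial D^2=S^1_v$. Let $M'$ be the resulting closed manifold.

The surgery turns $U_i$ into a product $P_i=S^1_u\times V$ with the same boundary as $U_i$. We let the circle act on $P_i$ by rotating $S^1_u$. Let $P_0$ be obtained from $Q$ by deleting the interiors of the $U_i$ and of invariant balls around the $2k$ fixed points. Then $P_0,\dots,P_m$ and these balls form an admissible decomposition of $M'$ with $2k$ caps. The pieces removed and inserted have a circle factor, so $\chi(M')=2k$.

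*The identification of $M'$.* Let $W_1$ be $Z\times[0,1]$ with the $m$ one-handles corresponding to the tubes. Attach to its upper boundary $Q$ a copy of $S^1_u\times D^2\times D^4$ along each $S^1_u\times S^1_v\times D^4$. This gives an oriented bordism $W$ from $Z$ to $M'$.

Up to homotopy, $W$ is obtained from $W_1\simeq Z\vee S^1\vee\dots\vee S^1$ by attaching $m$ solid tori along the maps $f_i$. Each contributes a $2$-cell attached along $\lambda_i$, and a $3$-cell. So $W$ is simply connected. In the exact sequence
$$H_3(W,W_1)\to H_2(Z)\to H_2(W)\to H_2(W,W_1)\to H_1(W_1),$$
the last map is an isomorphism, and the first has image $\langle h_1,\dots,h_m\rangle=\ker\varphi$. Hence $\varphi$ induces an isomorphism $\psi:H_2(W)\to H$. Since $H_2(Z)\to H_2(W)$ is onto and $w_2(W)$ restricts to $w_2(Z)$, the map $\psi$ is a marking.

Seen from the other end, $W$ is obtained from $M'$, up to homotopy, by attaching copies of $S^1\times D^4$ along $S^1\times S^3$, followed by $6$-cells. Only cells of dimension at least $4$ occur. Therefore $M'$ is simply connected, and $\psi$ restricts to a marking of $M'$ which is an isomorphism. In $\Omega_6(H,w)$ we have
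$$[M']=[Z]=[M].$$

If $\chi(M)\ge0$, then $\chi(M')=\chi(M)$, and $M'\cong M$ by Theorem 1.2.

If $\chi(M)=-2l<0$, then $k=0$ and $M'$ has no caps. Choose $l$ disjoint invariant neighborhoods $S^1\times D^5$ of free orbits in the interior of $P_0$. Take the connected sum with $S^3\times S^3$ inside each of them. This changes neither $H_2$ nor the bordism class, and it lowers the Euler characteristic to $-2l$. By Theorem 1.2 the result is $M$, now admissibly decomposed with $l$ caps of the second kind. ∎

## 5 Metrics of bounded curvature.

The local models in this section are those of [Gr] and [CG]. We give the details because the constants must not depend on the pieces $P_i$.

Consider a circle action without fixed points on a compact manifold, with generating vector field $\xi$. A *connection form* is an invariant $1$-form $\alpha$ with $\alpha(\xi)=1$. A *transverse metric* is an invariant positive semidefinite symmetric tensor $h$ with kernel $\mathbf R\xi$. Both exist by averaging, and both can be prescribed on a collar of the boundary using an invariant partition of unity. Locally $h$ is pulled back from a metric on a transversal, whose sectional curvature we denote by $K_h$.

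Fix a smooth nondecreasing function $\beta$ with $\beta=0$ on $(-\infty,1/4]$ and $\beta=1$ on $[3/4,\infty)$. For $L>0$ define $f_L$ on $[0,L+1]$ by
$$\log f_L(s)=-\int_{s-L}^{s}\beta .$$
Then $f_L=1$ near $0$ and $f_L=e^{-L}$ near $L+1$. Moreover $f_L(s)\le\min(1,e^{1-s})$, and the first two derivatives of $\log f_L$ are bounded independently of $L$.

**Lemma 5.1** *Fix $h$ and $\alpha$ as above.*

(1) *The volume of $g_\varepsilon=h+\varepsilon^2\alpha^2$ is proportional to $\varepsilon$, and $\limsup_{\varepsilon\to0}\sup|K_{g_\varepsilon}|\le\sup|K_h|$.*

(2) *On the product with $[0,L+1]$, the curvature and the volume of $ds^2+h+f_L^2\alpha^2$ are bounded independently of $L$.*

*Proof:* Write $f$ for $\varepsilon$ or $f_L$. Use local orthonormal frames consisting of $e_0=\xi/f$, the lifts $e_i\in\ker\alpha$ of an $h$-orthonormal frame on a transversal, and, in case (2), $\partial_s$. The only nonzero brackets are
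$$[e_i,e_j]=\sum_k c_{ij}^ke_k-f\,d\alpha(e_i,e_j)\,e_0,\qquad[\partial_s,e_0]=-(\log f)'\,e_0,$$
where the $c_{ij}^k$ do not depend on $f$.

By the Koszul formula, the curvature components are universal polynomials in these coefficients and their first derivatives along the frame. The coefficients are $\xi$-invariant, so their derivatives along $e_0$ vanish. In case (2) all remaining terms are bounded independently of $L$. In case (1) they converge uniformly to those of the product of $h$ with a line.

The volume form is proportional to $f$, which gives the statements on volume. ∎

**Proposition 5.2** *There is a constant $C$ such that a closed $6$-manifold with an admissible decomposition having $n$ caps has minimal volume at most $Cn$.*

*Proof:* For each of the four caps, with boundary $\Sigma$, fix once and for all a transverse metric $h_\Sigma$ and a connection form $\alpha_\Sigma$ on $\Sigma$. Fix also a metric on the cap equal to $ds^2+h_\Sigma+\alpha_\Sigma^2$ near $\Sigma$. We call a constant *universal* if it depends only on these choices and on $\beta$.

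*The caps.* For $0<\varepsilon<1$, attach to each cap the cylinder of Lemma 5.1 (2), with $L=\log(1/\varepsilon)$. The result has universally bounded curvature, and volume at most a universal constant $V_0$. Near its boundary the metric is $ds^2+h_\Sigma+\varepsilon^2\alpha_\Sigma^2$.

*The pieces $P_i$.* Choose on each $P_i$ a transverse metric and a connection form, with the following values on collars. Along a cap we take $ds^2+h_\Sigma$ and $\alpha_\Sigma$. Along $T^3\times S^2$, with angles $\theta_1,\theta_2,\theta_3$ and the round metric $\sigma$ on $S^2$, we take
$$ds^2+d\theta_2^2+d\theta_3^2+\sigma\quad\text{and}\quad d\theta_1\qquad\text{on the side of }P_0,$$
$$ds^2+d\theta_1^2+d\theta_3^2+\sigma\quad\text{and}\quad d\theta_2\qquad\text{on the side of }P_i .$$
Multiply all the transverse metrics by $R^2$, where $R\ge1$ is so large that their curvatures become at most $1$ in absolute value. The number $R$ depends on the decomposition, but not on $\varepsilon$.

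Along each cap, prolong $P_0$ by a cylinder with connection form $\alpha_\Sigma$ and transverse metric $ds^2+r(s)^2h_\Sigma$. Here $r$ decreases from $R$ to $1$, is constant near the ends, and satisfies $|r'|,|r''|\le1$. By the warped product formulas, the curvature of this transverse metric is at most $\sup|K_{h_\Sigma}|+1$ in absolute value.

Now give the pieces the metrics of Lemma 5.1 (1). For all sufficiently small $\varepsilon$ their curvature is universally bounded, and their volume tends to $0$ with $\varepsilon$. They match the metrics on the prolonged caps.

*The torus boundaries.* The two metrics induced on $T^3\times S^2$ are
$$\varepsilon^2d\theta_1^2+R^2d\theta_2^2+R^2(d\theta_3^2+\sigma)\qquad\text{and}\qquad R^2d\theta_1^2+\varepsilon^2d\theta_2^2+R^2(d\theta_3^2+\sigma).$$
With $L=\log(R/\varepsilon)$, join them by the metric
$$ds^2+(\varepsilon/f_L)^2d\theta_1^2+(Rf_L)^2d\theta_2^2+R^2(d\theta_3^2+\sigma)$$
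on $[0,L+1]\times T^3\times S^2$. Its curvature is bounded in terms of the first two derivatives of $\log f_L$ and of $R^{-2}\le1$, hence universally. Its volume is a constant times $\varepsilon R^4(L+1)$, which tends to $0$.

Inserting cylinders does not change the diffeomorphism type. We have thus constructed metrics on the given manifold with $|K|\le\Lambda$, for a universal $\Lambda$, and with volume at most $nV_0+o(1)$ as $\varepsilon\to0$. Multiplying them by $\Lambda$ gives the proposition, with $C=\Lambda^3V_0$. ∎

*Proof of Theorem 0.1:* The upper bound follows from Theorem 4.1 and Proposition 5.2. For the lower bound, the condition $|K_g|\le1$ bounds the full curvature tensor, and hence the Chern–Gauss–Bonnet integrand, by an absolute constant. ∎

**Corollary 5.3** *There are constants $c',C'>0$ such that every closed simply connected $6$-manifold satisfies*
$$c'|\chi(M)|\ \le\ \inf_g\int_M|\mathrm{Rm}_g|^3\,d\mathrm{vol}_g\ \le\ C'|\chi(M)|,$$
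*where the infimum is over all Riemannian metrics.*

*Proof:* The Chern–Gauss–Bonnet integrand is cubic in the curvature tensor, which gives the left inequality. If $|K_g|\le1$, the integral is at most an absolute constant times the volume, so Theorem 0.1 gives the right inequality. ∎

**Remark 5.4** (1) There are infinitely many manifolds with the cohomology ring of $\mathbf{CP}^3$, and their first Pontryagin classes are unbounded [Wa]. By Theorem 0.1, all the simply connected ones have minimal volume between $4c$ and $4C$.

(2) For a simply connected Calabi–Yau threefold $\chi=2(h^{1,1}-h^{1,2})$. Its minimal volume is therefore comparable to $|h^{1,1}-h^{1,2}|$, with constants independent of the threefold.

## References

[CG] Cheeger, J., Gromov, M., "Collapsing Riemannian manifolds while keeping their curvature bounded. I", *J. Differential Geom.* **23** (1986), 309–346.

[GoL] Goldstein, R., Lininger, L., "A classification of 6-manifolds with free $S^1$ actions", in *Lecture Notes in Math.* **298** (1972), 316–323, Springer.

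[Gr] Gromov, M., "Volume and bounded cohomology", *Publ. Math. IHÉS* **56** (1982), 5–99.

[GrL] Gromov, M., Lawson, H. B., "The classification of simply connected manifolds of positive scalar curvature", *Ann. of Math.* (2) **111** (1980), 423–434.

[Ja] Jang, D., "Circle actions on six dimensional oriented manifolds with isolated fixed points", arXiv:2108.07560.

[Ju] Jupp, P. E., "Classification of certain 6-manifolds", *Proc. Cambridge Philos. Soc.* **73** (1973), 293–300.

[Kr] Kreck, M., "Surgery and duality", *Ann. of Math.* (2) **149** (1999), 707–754.

[PP1] Paternain, G. P., Petean, J., "Minimal entropy and collapsing with curvature bounded from below", *Invent. Math.* **151** (2003), 415–450.

[PP2] Paternain, G. P., Petean, J., "Collapsing manifolds obtained by Kummer-type constructions", arXiv:math/0507099.

[To] Torres, R., "Some examples of vanishing Yamabe invariant and minimal volume, and collapsing of inequivalent smoothings and PL-structures", arXiv:1502.03731.

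[Wa] Wall, C. T. C., "Classification problems in differential topology. V. On certain 6-manifolds", *Invent. Math.* **1** (1966), 355–374.
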